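\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb,stmaryrd}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem{Remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\diverge}{div}
\def\rj{\llbracket\rho\rrbracket}
\def\T{\mathrm{T}}
\def\R{\mathbb{R}}
\def\D{\mathbb{D}}
\def\cK{\mathcal{K}}
\def\cP{\mathcal{P}}
\def\cD{\mathcal{D}}
\def\cO{\mathcal{O}}
\def\one{\mathbf{1}}
\def\zl{\underline{z}}
\def\zu{\overline{z}}

\title[The viscous Rayleigh--Taylor problem]{The viscous Rayleigh--Taylor problem:\\ overturning of the interface in finite time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a heavy viscous incompressible fluid lying above a lighter one in a two-dimensional periodic channel, without surface tension. The densities and viscosities are otherwise arbitrary. We prove that every non-flat graph interface released from rest ceases to be a graph in finite time, however small it is initially. This holds for all finite-energy weak solutions. For generic perturbations of amplitude $\iota$, an overhang whose area is bounded below independently of $\iota$ forms at time $\Lambda^{-1}\log(1/\iota)+O(1)$, where $\Lambda$ is the largest linear growth rate. The main step is a rigidity theorem for incompressible flows that keep an interface graphical.
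\end{abstract}

\maketitle

\section{Introduction}

\subsection{Formulation of the problem in Eulerian coordinates}

This paper concerns the late stage of the Rayleigh--Taylor instability of two immiscible, viscous, incompressible fluids. The fluids fill the channel
\[
\Omega=\T\times(-b,d),\qquad \T=\R/2\pi L\mathbb{Z},
\]
whose points we write as $(x,z)$. Here $L,b,d>0$, and $H=b+d$ is the total depth. Suppose for the moment that the interface is a graph $\{z=\eta(t,x)\}$, normalized by $\int_\T\eta=0$. The fluid above it has density $\rho_+$ and viscosity $\mu_+$, and the fluid below it has density $\rho_-$ and viscosity $\mu_-$. These are positive constants, and our only assumption on them is
\[
\rj:=\rho_+-\rho_->0 .
\]
With $\D u=\nabla u+\nabla u^T$, gravity $g>0$, and the unit normal $\mathbf n$, the equations of motion are
\begin{equation}\label{classical}
\begin{cases}
\rho_\pm(\partial_tu+u\cdot\nabla u)+\diverge(pI-\mu_\pm\D u)=-g\rho_\pm e_2,\quad \diverge u=0&\text{in }\{\pm(z-\eta)>0\},\\
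\llbracket u\rrbracket=0,\quad \llbracket pI-\mu\D u\rrbracket\mathbf n=0,\quad \partial_t\eta=u_2-u_1\partial_x\eta&\text{on }\{z=\eta\},\\
u=0&\text{on }\partial\Omega .
\end{cases}
\end{equation}

We will also consider the \emph{surface-internal wave problem}, in which the upper wall is replaced by a free surface $\{z=d+\eta_+(t,x)\}$ with $\int_\T\eta_+=0$. This surface moves with the fluid, and the stress on it is a constant atmospheric pressure. This is the system of Wang and Tice \cite{WT}, without surface tension and restricted to planar motions.

\subsection{Reformulation via the indicator function}

The system \eqref{classical} cannot describe an interface that has overturned, so we pass to the indicator function $\chi$ of the light fluid. Set
\[
\rho=\rho_+-\rj\chi,\qquad \mu=\mu_++(\mu_--\mu_+)\chi,\qquad \beta=g\rj .
\]
The flat equilibrium is $\bar\chi=\one_{\{z<0\}}$, and we always assume that $\int_\Omega\chi=\int_\Omega\bar\chi$. The kinetic energy, the dissipation, and the potential energy released relative to $\bar\chi$ are
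\[
\cK=\frac12\int_\Omega\rho|u|^2,\qquad \cD=\frac12\int_\Omega\mu|\D u|^2,\qquad \cP=\beta\int_\Omega(\chi-\bar\chi)z=\beta\int_\Omega|\chi-\bar\chi||z| .
\]
Let $V$ be the space of divergence-free fields in $H^1_0(\Omega)$. A \emph{weak solution} with data $(\chi_0,u_0)$ is a pair
\[
\chi\in C([0,\infty);L^1(\Omega;\{0,1\})),\qquad u\in L^\infty_{loc}([0,\infty);L^2)\cap L^2_{loc}([0,\infty);V)
\]
such that, for almost every $t$, all $\varphi\in H^1(\Omega)$ and all $v\in V$,
\begin{gather}
\int_\Omega\chi(t)\varphi=\int_\Omega\chi_0\varphi+\int_0^t\!\!\int_\Omega\chi u\cdot\nabla\varphi,\label{transport}\\
\int_\Omega(\rho u)(t)\cdot v=\int_\Omega\rho_0u_0\cdot v+\int_0^t\!\!\int_\Omega\big[(\rho u\otimes u-\mu\D u):\nabla v+\beta\chi v_2\big],\label{momentum}\\
\cK(t)-\cP(t)+\int_0^t\cD\le\cK(0)-\cP(0).\label{energy}
\end{gather}
This is the class of the global existence theory of Lions \cite[Chapter 2]{L}. It contains the global classical solutions of \eqref{classical}. We use neither uniqueness nor any further regularity.

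For a general $\chi$ we define the column height and the \emph{overhang} by
\[
\eta(t,x)=\int_{-b}^d(\chi-\bar\chi)\,dz,\qquad \cO(t)=\big\|\chi(t)-\one_{\{z<\eta(t,x)\}}\big\|_{L^1(\Omega)} .
\]
Thus $\cO$ is the area that changes phase when each vertical column is sorted with its light fluid at the bottom. It depends continuously on $\chi\in L^1$. It vanishes exactly when the light fluid fills the region below the graph of some measurable function.

\subsection{Main results}

The physical description of the Rayleigh--Taylor instability has several stages \cite{Ku}. A small ripple grows exponentially, develops into fingers, and then overturns and rolls up. The mathematical theory of the viscous problem covers the first stage. In particular, Wang and Tice \cite{WT} constructed solutions of size $\iota$ that reach a small fixed size in a time of order $\log(1/\iota)$. At that time the interface is still a graph of small slope. Our first theorem shows that overturning does follow, and that it needs no special choice of data.

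\begin{theorem}\label{main1}
Let $(\chi,u)$ be a weak solution with $\chi_0\ne\bar\chi$ and $\cK(0)\le\cP(0)$. (The second condition is automatic if $u_0=0$.) Then the open set $\{t>0\mid\cO(t)>0\}$ is unbounded.

More generally, if a weak solution with arbitrary data has $\cO(t)=0$ for all large $t$, then $\chi(t)\to\bar\chi$ in $L^1$ and $\int_0^\infty\cD\le\cK(0)-\cP(0)$.
\end{theorem}

The second theorem shows that for small data the overhang is macroscopic, and it determines the time of formation up to a bounded error. Let $\Lambda>0$ be the largest linear growth rate, defined in \eqref{Lambda}. It is attained at finitely many horizontal frequencies.

\begin{theorem}\label{main2}
Let $\zeta\in L^\infty(\T)$ have zero mean and a nonzero Fourier coefficient at some frequency with growth rate $\Lambda$. There exist $c,C,\iota_0>0$ with the following property. For $0<\iota<\iota_0$, every weak solution with $\chi_0=\one_{\{z<\iota\zeta(x)\}}$ and $u_0=0$ satisfies $\cO(t)\le C\iota e^{\Lambda t}$ for all $t\ge0$, and
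\[
\cO(t^\iota)\ge c\quad\text{at some time $t^\iota$ with}\quad\Big|t^\iota-\frac1\Lambda\log\frac1\iota\Big|\le C .
\]
\end{theorem}

For the surface-internal wave problem we obtain the analogue of Theorem \ref{main1}, provided that the upper surface does not itself become infinitely steep. The energy is now
\[
\mathcal E=\cK+\frac g2\int_\T\big(\rho_+\eta_+^2-\rj\eta^2\big).
\]

\begin{theorem}\label{main3}
The equilibrium $u=0$, $\eta=\eta_+=0$ is the only global smooth solution of the surface-internal wave problem with $-b<\eta<d+\eta_+$, $\mathcal E(0)\le0$ and $\sup_{t\ge0}\|\partial_x\eta_+(t)\|_{L^\infty}<\infty$.
\end{theorem}

\begin{Remark}
By Theorem \ref{main1}, the graph formulation \eqref{classical} has no nontrivial global solution starting from rest. If the interface is initially a $C^1$ graph and remains a $C^1$ curve, it must acquire a vertical tangent in finite time and fold over. For the persistence of regularity when $\mu_+=\mu_-$, see \cite{DM,GG,JW}. Some condition on $u_0$ is necessary, since a horizontal shear flow keeps a flat interface flat. The energies $\cK-\cP$ and $\mathcal E$ are negative, to leading order, on every growing mode of the corresponding linearized problem.
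\end{Remark}

\begin{Remark}
Planar solutions also solve the three-dimensional equations, so overturning from arbitrarily small data occurs in three dimensions too. We do not prove that every three-dimensional perturbation overturns, and we do not treat surface tension or infinite depth. Theorem \ref{main1} gives no explicit time bound, and the constants in Theorem \ref{main2} come from a compactness argument.
\end{Remark}

Let us describe the difficulty. The total dissipation is finite, so the density becomes independent of $x$ in a weak sense as $t\to\infty$. The energy inequality prevents a return to the flat interface. A graph could meet both requirements by forming thinner and thinner vertical fingers, and we have to exclude this with no bound on the slope. The exclusion turns out to be purely kinematic. For $f\in L^\infty(\Omega)$ and $\phi\in L^1(-b,d)$, let $G_\phi[f]$ be the function on $\T$ with zero mean such that
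\[
\partial_xG_\phi[f](x)=\int_{-b}^df(x,z)\phi(z)\,dz-\frac1{|\T|}\int_\Omega f\phi .
\]
For an evenly spread array of fingers, the size of $G_\phi[\chi]$ measures the width of the fingers.

\begin{theorem}\label{rigidity}
Assume the following.
\begin{enumerate}
\item $u\in L^2(0,\infty;V)$, and $\chi\in C([0,\infty);L^1)$ satisfies \eqref{transport}.
\item For every $t\ge0$ we have $\chi(t)=\one_{\{z<\eta(t,x)\}}$, where $\eta(t):\T\to[-b,d]$ is measurable and has zero mean.
\item $\int_0^\infty\|G_\phi[\chi(t)]\|_{L^2(\T)}^2\,dt<\infty$ for all $\phi$ in a dense subset of $L^1(-b,d)$.
\end{enumerate}
Then $\liminf_{t\to\infty}\|\eta(t)\|_{L^1(\T)}=0$.
\end{theorem}

General lower bounds on mixing, such as those of Crippa and De Lellis \cite{CD}, cannot give this. Flows bounded in $H^1$ can mix exponentially fast \cite{YZ}, and such a flow run at speed $C/(1+t)$, with $C$ large, is compatible with (1) and (3).

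Our proof combines two facts. First, under (2) a light particle never passes over a heavy one. Second, under (1) and (3), two particles whose horizontal distance is comparable to the finger width rarely exchange their vertical order. A row of alternating high light particles and low heavy particles, which we call a comb, therefore traps the fluid between its members. A comb could still be lost by being stretched horizontally. To prevent this we enclose it in a coarser comb, and argue by induction on the scale. Following a very fine comb backward in time, we find that arbitrarily fine oscillations were already present at one fixed time. This contradicts the Lebesgue differentiation theorem.

We close with the earlier results nearest to ours. The linear theory goes back to Rayleigh and Taylor; see \cite{Ch}, and \cite{GT} for a variational treatment with viscosity. Nonlinear instability of a sharp viscous interface was proved by Pr\"uss and Simonett \cite{PS} with surface tension, and by Wang and Tice \cite{WT} with and without it; see also \cite{JJZ}. These works concern escape from a small neighborhood of the equilibrium. Granero-Belinch\'on and Shkoller \cite{GSh} studied turn-over in an asymptotic model of the inviscid problem. Turning of specially constructed interfaces with a nearly vertical tangent was proved in \cite{CCFGL} for the Muskat and water wave problems.

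For gravity Stokes flow in infinite depth, exponentially growing small solutions were constructed in \cite{GGS}. In the same setting, Gancedo, Granero-Belinch\'on, Hu, Salguero and Yao \cite{GGHSY} proved turning for specially constructed curves, and infinite-time growth of the length or the curvature for symmetric unstable interfaces. For the inhomogeneous Navier--Stokes equations with constant viscosity, Jiang and Wang \cite{JW} proved that the weak limits of the density are hydrostatic, and that arbitrarily small perturbations can release a definite amount of energy. These long-time results leave open whether the interface stays a graph. To our knowledge, overturning from arbitrarily small data was not known for \eqref{classical}, even for equal viscosities.

Several of our tools are borrowed. The use of the potential energy to force small scales follows Kiselev and Yao \cite{KY}, and Lemma \ref{global} is a version for weak solutions of an estimate in \cite{JW}. Maximal functions along trajectories come from \cite{CD}, and Lemma \ref{crossing} uses Kac's device for counting zeros \cite{Ka}. Section \ref{small} adapts the bootstrap of Guo and Strauss \cite{GS}, also used in \cite{WT}, to the energy class.

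\medskip
\noindent\textbf{Notation.} We write $\|\cdot\|_k$ for the $H^k$ norm on $\Omega$ or $\T$, $|A|$ for Lebesgue measure, and $\langle f\rangle_I$ for the average of $f$ over $I$. Functions on $\T$ are identified with periodic functions on $\R$. We write $M$ for the centered Hardy--Littlewood maximal operator in $x$, which is bounded on $L^2(\T)$. The positive constants $c,C$ may change from line to line. On $V$, $\cD$ is comparable to $\|u\|_1^2$, and $u_2$ has zero mean on each horizontal line. The pressure plays no further role, and $p,q$ will denote fluid particles. Sections \ref{linear} and \ref{small} are needed only for Theorem \ref{main2}.

\section{Linear instability}\label{linear}

We recall the growing modes in a form suited to weak solutions; compare \cite{GT,WT}. Let $\bar\rho,\bar\mu$ be the density and viscosity of $\bar\chi$, and put
\[
\mathfrak m(u,v)=\int_\Omega\bar\rho\,u\cdot v,\qquad \mathfrak a(u,v)=\frac12\int_\Omega\bar\mu\,\D u:\D v .
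\]
Let $(f_j)$ be the orthonormal basis of sines and cosines for the functions in $L^2(\T)$ with zero mean. Thus $f_j''=-k_j^2f_j$ with $k_j>0$. Set $\tau_j(v)=\int_\T v_2(x,0)f_j\,dx$. The trace theorem gives
\begin{equation}\label{trace}
\sum_jk_j\tau_j(v)^2\le C\|v\|_1^2\quad\text{for }v\in V .
\end{equation}

\begin{lemma}\label{modes}
For each $j$ there are unique $\lambda_j>0$ and $w_j\in V$ such that $\tau_j(w_j)=1$ and
\begin{equation}\label{eigen}
\lambda_j^2\,\mathfrak m(w_j,v)+\lambda_j\,\mathfrak a(w_j,v)=\beta\tau_j(v)\quad\text{for all }v\in V .
\end{equation}
The fields $w_j$ are Lipschitz and mutually $\mathfrak m$-orthogonal, and $w_{j,2}(x,0)=f_j(x)$. The number $\lambda_j$ depends on $j$ only through $k_j$, and $\lambda_j\le C/k_j$.
\end{lemma}

\begin{proof}
For any $\lambda>0$ in place of $\lambda_j$, the Lax--Milgram theorem gives a unique solution $w^\lambda$ of \eqref{eigen}, and
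\[
\tau_j(w^\lambda)=\sup_{0\ne v\in V}\frac{\beta\tau_j(v)^2}{\lambda^2\mathfrak m(v,v)+\lambda\mathfrak a(v,v)} .
\]
This is continuous in $\lambda$ and decreases strictly from $\infty$ to $0$, so it equals $1$ exactly once. By translation invariance it depends on $j$ only through $k_j$.

For both forms, $V$ is the orthogonal sum of the horizontal shear flows and the spaces
\[
V_i=\{(-\psi'(z)f_i'(x),\psi(z)f_i''(x))\mid\psi\in H^2_0(-b,d)\}.
\]
The functional $\tau_j$ vanishes on every summand except $V_j$, so $w_j\in V_j$. This gives the orthogonality and the trace of $w_j$. The profile $\psi$ of $w_j$ solves a fourth-order equation with constant coefficients on $(-b,0)$ and on $(0,d)$. Hence $\psi\in W^{2,\infty}$ and $w_j$ is Lipschitz. Finally, $\lambda_j\mathfrak a(w_j,w_j)\le\beta$ by \eqref{eigen}, and $k_j\le C\mathfrak a(w_j,w_j)$ by \eqref{trace}.
\end{proof}

Equation \eqref{eigen} says that $(u,\eta)=e^{\lambda_jt}(w_j,f_j/\lambda_j)$ solves the linearization of \eqref{classical}. Since $\lambda_j\to0$, we may define
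\begin{equation}\label{Lambda}
\Lambda=\max_j\lambda_j>0 .
\end{equation}

\section{Nonlinear energy estimates}

\subsection{Estimates for arbitrary data}

The quantity $\cP$ is bounded by $\beta H|\Omega|$. Thus \eqref{energy} bounds $u$ in $L^\infty(0,\infty;L^2)\cap L^2(0,\infty;V)$. The momentum equation transfers this bound to the buoyancy force.

\begin{lemma}\label{global}
For every weak solution and every $\phi\in C_c^\infty(-b,d)$,
\begin{equation}\label{Gbound}
\|G_\phi[\chi(t)]\|_0\le C_\phi\int_t^{t+1}\sqrt{\cD}\,ds,\qquad\text{and hence}\qquad\int_0^\infty\|G_\phi[\chi(t)]\|_0^2\,dt\le C_\phi .
\end{equation}
The constants depend on the solution only through an upper bound for $\cK(0)$. Moreover, $\cP(t)$ has a limit as $t\to\infty$.
\end{lemma}

\begin{proof}
Let $\mathcal F(t)$ be the supremum of $\int_\Omega\chi(t)v_2$ over $v\in V$ with $\|v\|_1\le1$. Fix such a $v$, and fix $\psi\in C_c^\infty(0,1)$ with integral $1$. By \eqref{momentum},
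\[
\beta\int\psi(s-t)\int_\Omega\chi v_2\,ds=\int\!\!\int_\Omega\big[\psi(s-t)(\mu\D u-\rho u\otimes u):\nabla v-\psi'(s-t)\rho u\cdot v\big]\,ds .
\]
Since $\|u\|_{L^4}^2\le C\|u\|_0\|u\|_1$, the right side is at most $C\int_t^{t+1}\|u\|_1$. By \eqref{transport}, we also have $|\int_\Omega(\chi(s)-\chi(t))v_2|\le\int_t^{t+1}\|u\|_0$ for $s\in[t,t+1]$. Therefore $\mathcal F(t)\le C\int_t^{t+1}\sqrt\cD$, and $\mathcal F\in L^2(0,\infty)$.

Now let $f$ have zero mean and solve $f''=-G_\phi[\chi(t)]$ on $\T$, and take $v=(-f\phi',f'\phi)\in V$. Then $\int_\Omega\chi v_2=\|G_\phi\|_0^2$ and $\|v\|_1\le C_\phi\|G_\phi\|_0$. Hence $\|G_\phi\|_0\le C_\phi\mathcal F$, which proves \eqref{Gbound}. Finally, $|\cP'|=\beta|\int_\Omega\chi u_2|\le\beta\mathcal F\|u\|_1$ is integrable on $(0,\infty)$.
\end{proof}

\subsection{Estimates for small data}\label{small}

Write $\tilde\chi=\chi-\bar\chi$. When $\cP$ is small, $\tilde\chi$ acts like the measure $\eta\,dx$ on $\{z=0\}$, whatever the shape of the interface.

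\begin{lemma}
We have $\frac\beta2\|\eta\|_0^2\le\cP$ and $\|\tilde\chi\|_0^2=\|\tilde\chi\|_{L^1}\le C\cP^{1/2}$. For $f\in H^1(\Omega)$,
\begin{equation}\label{concentrate}
\Big|\int_\Omega\tilde\chi f-\int_\T\eta f(x,0)\,dx\Big|\le C\cP^{3/5}\|f\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $m_\pm(x)=\int_{\pm z>0}|\tilde\chi|\,dz$. Then $\eta=m_+-m_-$ and $\int|z||\tilde\chi|\,dz\ge(m_+^2+m_-^2)/2$, which gives the first two bounds. For \eqref{concentrate} we split $\int_\Omega\tilde\chi\,(f-f(\cdot,0))$ at $|z|=s$. In the inner region,
\[
|f(x,z)-f(x,0)|\le s^{1/2}\|\partial_zf(x,\cdot)\|_{L^2},
\]
so this region contributes at most $C(s\cP)^{1/2}\|f\|_1$. The set $\{|z|>s,\ \tilde\chi\ne0\}$ has measure at most $C\cP/s$, and $\|f-f(\cdot,0)\|_{L^4(\Omega)}\le C\|f\|_1$. Thus the outer region contributes at most $C(\cP/s)^{3/4}\|f\|_1$. Take $s=\cP^{1/5}$.
\end{proof}

\begin{Proposition}\label{escape}
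Let $\zeta$ be as in Theorem \ref{main2}. There are $\theta_0,c,C>0$ such that, for small $\iota$ and $T^\iota=\Lambda^{-1}\log(\theta_0/\iota)$, every weak solution with the data of that theorem satisfies
\[
\int_0^t\cD\le\cP(t)\le C\iota^2e^{2\Lambda t}\quad\text{for }t\le T^\iota,\qquad\quad\cP(t)\ge c\quad\text{for }t\ge T^\iota .
\]
\end{Proposition}

\begin{proof}
Since $u_0=0$, \eqref{energy} gives
\begin{equation}\label{en0}
\cK(t)+\int_0^t\cD\le\cP(t).
\end{equation}
Inequalities that involve $\cK$ hold for almost every $t$, and the others extend to all $t$ by continuity. We will use the identity $\int_\Omega\bar\chi\,u\cdot\nabla\varphi=\int_\T(u_2\varphi)(x,0)\,dx$.

\emph{Step 1 -- High frequencies.} Let $\eta_j=\int_\T\eta f_j$. From \eqref{transport} and \eqref{concentrate},
\begin{equation}\label{Pprime}
\eta_j'=\tau_j(u)+O_j(\cP^{1/4}\cD^{1/2}),\qquad\cP'=\beta\int_\Omega\tilde\chi u_2=\beta\sum_j\eta_j\tau_j(u)+O(\cP^{3/5}\cD^{1/2}).
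\end{equation}
Set
\[
Q=\cP-\frac\beta2\sum_{k_j\le m}\eta_j^2\ \ge\ \frac\beta2\sum_{k_j>m}\eta_j^2 .
\]
By \eqref{trace} and \eqref{Pprime}, $Q'\le C_0m^{-1/2}(Q\cD)^{1/2}+C_m\cP^{3/5}\cD^{1/2}$, with $C_0$ independent of $m$. We fix $m$ so large that $k_j\le m$ whenever $\lambda_j=\Lambda$, and that
\begin{equation}\label{Qprime}
Q'\le\frac12\cD+\frac\Lambda2Q+C\cP^{6/5}.
\end{equation}

\emph{Step 2 -- Low frequencies.} For $k_j\le m$ let
\[
y_j=\lambda_j\int_\Omega\rho u\cdot w_j+\beta\int_\Omega\tilde\chi\,w_{j,2},
\]
and let $y$ be the finite vector of these numbers. We identify $y$ with its absolutely continuous representative. Note that $|y|\le C\cP^{1/2}$. Use $v=w_j$ in \eqref{momentum} and $\varphi=w_{j,2}$ in \eqref{transport}. Since $w_j$ is Lipschitz,
\[
y_j'=-\lambda_j\mathfrak a(u,w_j)+\beta\tau_j(u)+\lambda_j\beta\int_\Omega\tilde\chi w_{j,2}+O\big(\|u\|_0^2+\|\tilde\chi\|_0\|u\|_1\big).
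\]
By \eqref{eigen} and \eqref{en0}, this yields
\begin{equation}\label{yode}
y_j'=\lambda_jy_j+O(\cP^{1/4}\cD^{1/2}),\qquad y_j(0)=\beta\iota\int_\T\zeta f_j+O(\iota^2).
\end{equation}

By \eqref{concentrate}, $\beta\eta_j=y_j-\lambda_j\int_\Omega\rho u\cdot w_j+O(\cP^{3/5})$. The Gram matrix of the fields $\lambda_jw_j$ in $L^2(\rho\,dx\,dz)$ differs by $O(\cP^{1/2})$ from the diagonal matrix with entries $\beta-\lambda_j\mathfrak a(w_j,w_j)<\beta$. So there are $\nu,\cP_0>0$ such that its norm is at most $(1-2\nu)\beta$ whenever $\cP\le\cP_0$. In that case Young's inequality gives
\[
\cP-Q=\frac\beta2\sum_{k_j\le m}\eta_j^2\le(1-\nu)\cK+C(|y|^2+\cP^{6/5}).
\]
Together with \eqref{en0}, this implies
\begin{equation}\label{coercive}
\max\Big\{\nu\cP,\int_0^t\cD\Big\}\le Q+C(|y|^2+\cP^{6/5}).
\end{equation}
Integrating \eqref{Qprime} and using \eqref{coercive}, we find
\begin{equation}\label{Qint}
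Q\le\Lambda\int_0^tQ+C\Big(\iota^2+|y|^2+\cP^{6/5}+\int_0^t\cP^{6/5}\Big).
\end{equation}

\emph{Step 3 -- Bootstrap.} Put $\theta(t)=\iota e^{\Lambda t}$. Suppose that $\cP\le B\theta^2$ on $[0,T]$, where $T\le T^\iota$, $B\ge1$, $\theta_0\le1$ and $B\theta_0^2\le\cP_0$. We split Duhamel's formula for \eqref{yode} into unit time intervals and use \eqref{en0} on each. This gives
\begin{equation}\label{duhamel}
|y_j(t)-e^{\lambda_jt}y_j(0)|\le CB^{3/4}\sum_{i\ge0}e^{\Lambda i}\big(\theta(t)e^{-\Lambda i}\big)^{3/2}\le CB^{3/4}\theta(t)^{3/2}.
\end{equation}
Gronwall's inequality in \eqref{Qint}, followed by \eqref{coercive}, now yields
\[
\cP\le C_1\theta^2\big(1+B^{3/2}\theta_0^{2/5}\big)\quad\text{on }[0,T].
\]
Here $C_1\ge1$ is independent of $B,\theta_0,\iota$, and we may assume that $\cP(0)\le C_1\iota^2$. Take $B=4C_1$ and then $\theta_0$ small. By continuity, $\cP\le B\theta^2$ on all of $[0,T^\iota]$.

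\emph{Step 4 -- Lower bound.} Choose $j$ with $\lambda_j=\Lambda$ and $\int_\T\zeta f_j\ne0$. After decreasing $\theta_0$, \eqref{yode} and \eqref{duhamel} give $|y_j(T^\iota)|\ge c\theta_0$. Hence $\cP(T^\iota)\ge c$. By \eqref{Pprime} we have $\cP'\le C(\cP\cD)^{1/2}$, and by Step 3 we have $\int_0^{T^\iota}\cP\le C$. Thus $\int_0^{T^\iota}\cD\ge c$ for small $\iota$. Now \eqref{en0} gives $\cP(t)\ge c$ for all $t\ge T^\iota$.
\end{proof}

\section{Rigidity of transported graphs}

In this section we prove Theorem \ref{rigidity}. We lift the motion to the strip $\R\times[-b,d]$ and use the measure-preserving flow $X(t,p)$ of Lemma \ref{flow}. A \emph{particle} is a label $p$ outside the exceptional null set of that lemma. It is \emph{light} if $\chi(0,p)=1$ and \emph{heavy} otherwise.

\subsection{Typical intervals}

For a bounded interval $I\subset\R$ and $z\in[-b,d]$, let
\[
F_I^\pm(t,z)=\big\langle\max\{\pm(\eta(t,\cdot)-z),0\}\big\rangle_I .
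\]
Thus $|I|F_I^+$ is the area of light fluid over $I$ above the height $z$, and $|I|F_I^-$ is the area of heavy fluid over $I$ below it. We write $F^\pm$ when $I$ is a full period. Since $\eta$ has zero mean, $F^+(t,0)=F^-(t,0)=\frac12\langle|\eta|\rangle_\T$.

We suppose from now on that Theorem \ref{rigidity} fails. After a shift of time, there is $\kappa\in(0,H]$ with
\begin{equation}\label{kappa}
F^\pm(t,0)\ge\kappa\quad\text{for all }t\ge0 .
\end{equation}
Set $\gamma=\kappa^2/(80H)$. Fix an even integer $n$ so large that
\begin{equation}\label{constants}
\frac{100H}{\kappa n}\le N^{-2/3},\qquad\text{where }N:=\frac{2Hn}\gamma .
\end{equation}
This is possible because the left side is of order $n^{-1}$ and the right side is of order $n^{-2/3}$. Note that $N\ge160n$ and $n\ge100H/\kappa\ge100$. Finally, put
\[
\delta=\frac\gamma{8(n+1)},\qquad\epsilon=\frac{\delta^2}{432N^5}.
\]
All these constants depend only on $\kappa$ and $H$.

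Define the levels $\ell_-(t)<0<\ell_+(t)$ by $F^\pm(t,\ell_\pm(t))=\gamma$. We call $I$ \emph{typical} at time $t$ if $|F_I^\pm(t,z)-F^\pm(t,z)|\le\gamma/2$ for both signs and all $z$. Over a typical interval $I$ the following hold.
\begin{enumerate}
\item[(T1)] The light fluid above $\ell_+$ and the heavy fluid below $\ell_-$ each have area at least $\gamma|I|/2$.
\item[(T2)] Each fluid has area at least $\kappa|I|/2$ in $I\times(\ell_-,\ell_+)$.
\end{enumerate}
Indeed, $F_I^\pm(t,\ell_\pm)\ge\gamma/2$ and $F_I^\pm(t,0)-F_I^\pm(t,\ell_\pm)\ge\kappa-2\gamma\ge\kappa/2$.

The next lemma provides a square-integrable upper bound for the local finger width.

\begin{lemma}\label{width}
There is a continuous function $\alpha\ge0$ on $[0,\infty)\times\T$, with $\alpha\in L^2((0,\infty)\times\T)$, that has the following property. If $r>0$ and $\alpha(t,\xi)\le Nr$, then every interval $I\subset[\xi-2N^2r,\xi+2N^2r]$ with $|I|\ge r$ is typical at time $t$.
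\end{lemma}

\begin{proof}
Write $G_\phi=G_\phi[\chi(t)]$. Since $0\le\chi\le1$, we have $|\partial_xG_\phi|\le\|\phi\|_{L^1}$. Moreover $F_I^\pm-F^\pm=\pm\langle\partial_xG_\phi\rangle_I$, with $\phi=\one_{(z,d)}$ for the upper sign and $\phi=\one_{(-b,z)}$ for the lower sign. These functions $\phi$ form a compact subset of $L^1$. We approximate it within $\gamma/8$ by finitely many functions $\phi_i$ from hypothesis (3), with $\|\phi_i\|_{L^1}\le2H$. Let $G=\sum_i|G_{\phi_i}|$.

Put $s=\gamma/(32H)$. Take the piecewise linear cutoff on $I$ that vanishes at the endpoints and equals $1$ at distance at least $s|I|$ from them. Integration by parts against it gives
\[
|\langle\partial_xG_{\phi_i}\rangle_I|\le4Hs+\frac1{s|I|^2}\int_IG\le\frac\gamma8+\frac{4N^2}{sr}MG(t,\xi).
\]
Define $\alpha=16N^3(s\gamma)^{-1}MG$. If $\alpha(t,\xi)\le Nr$, the last term is at most $\gamma/4$, so $I$ is typical. Hypothesis (3) and the maximal theorem give $\alpha\in L^2$. The map $(t,\xi)\mapsto G(t,\xi+\cdot)$ is continuous into $L^\infty$, so $\alpha$ is continuous.
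\end{proof}

We measure the vertical shear by
\[
\omega(t,\cdot)=M\Big(\int_{-b}^d|\partial_xu_2(t,\cdot,z)|\,dz\Big),\qquad\omega\in L^2((0,\infty)\times\T).
\]
For almost every $t$ and every interval $I$ centered at $\xi$,
\begin{equation}\label{shear}
\int_{-b}^d|u_2(t,x,z)-u_2(t,x',z)|\,dz\le|I|\,\omega(t,\xi)\quad\text{for }x,x'\in I .
\end{equation}

\subsection{Combs}\label{combs}

A \emph{guide} on a compact time interval $J$ is a pair of continuous functions $\xi:J\to\R$ and $a:J\to(0,\infty)$ such that
\begin{equation}\label{guide}
a(t)\ge\alpha(t,\xi(t))\quad\text{on }J,\qquad\quad\int_Ja(t)\,\omega(t,\xi(t))\,dt\le\epsilon .
\end{equation}
We fix a guide in this subsection and the next. For $r>0$ define the \emph{window}
\[
U_r(t)=[\xi(t)-2W_r(t),\ \xi(t)+2W_r(t)],\qquad W_r(t)=Nr^{2/3}a(t)^{1/3}.
\]
Lemma \ref{width} shows that
\begin{equation}\label{typical}
\text{if }a(t)\le Nr,\text{ then every interval }I\subset U_r(t)\text{ with }|I|\ge r\text{ is typical at time }t.
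\end{equation}

For particles $p,q$ we write $q\in E_r(p)$ if one of the following happens at some time $t\in J$.
\begin{enumerate}
\item[(i)] They have the same height, and both abscissae lie in $U_{Nr}(t)$.
\item[(ii)] They have the same abscissa, one is light, the other is heavy, and the light one is strictly higher.
\end{enumerate}
This relation is symmetric. By Lemma \ref{crossing}(2), the pairs in (ii) form a null set. For (i) we apply Lemma \ref{crossing}(1) to the set where $|x-\xi|,|x'-\xi|<3W_{Nr}$. With \eqref{shear} this gives
\begin{equation}\label{pairs}
\int|E_r(p)|\,dp\le2\int_J(6W_{Nr})^3\,\omega(t,\xi)\,dt=432N^5r^2\int_Ja\,\omega(t,\xi)\,dt\le\delta^2r^2 .
\end{equation}
The exponents in $W_r$ were chosen so that \eqref{pairs} holds for every $r>0$ at once.

Let $I_0,\dots,I_n$ be adjacent open intervals of length $r$, listed from left to right, and typical at a time $s\in J$. An \emph{$r$-comb planted at time $s$} over these intervals is a family of particles $p_0,\dots,p_n$, called markers, with positions $X(t,p_k)=(x_k(t),z_k(t))$ and the following properties.
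\begin{enumerate}
\item[(C1)] $x_k(s)\in I_k$. For even $k$, $p_k$ is light and $z_k(s)>\ell_+(s)$. For odd $k$, $p_k$ is heavy and $z_k(s)<\ell_-(s)$.
\item[(C2)] $|E_r(p_k)|\le\delta r$ for all $k$.
\item[(C3)] $p_j\notin E_r(p_k)$ for $j\ne k$.
\end{enumerate}
The \emph{exceptional set} of the comb is $E=\bigcup_kE_r(p_k)$. It satisfies $|E|\le\gamma r/8$.

\begin{lemma}\label{plant}
Given such intervals and a set $E'$ with $|E'|\le\gamma r/8$, there is an $r$-comb over them with no marker in $E'$. The marker $p_2$ may be prescribed, if it lies outside $E'$ and satisfies {\rm(C1)} and {\rm(C2)}.
\end{lemma}

\begin{proof}
Choose the markers one at a time. By (T1), the particles that satisfy (C1) for a given $k$ have measure at least $\gamma r/2$. By \eqref{pairs}, those that violate (C2) have measure at most $\delta r$. The markers already chosen exclude measure at most $n\delta r$ through (C3). Including $E'$, we exclude at most $\gamma r/4$.
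\end{proof}

We say that a comb \emph{stays in its window} on $[s,t]\subset J$ if $x_k(\tau)\in U_r(\tau)$ for all $k$ and all $\tau\in[s,t]$. We write
\[
\zl=\max_{k\text{ odd}}z_k,\qquad\zu=\min_{k\text{ even}}z_k .
\]

\begin{lemma}\label{trap}
Suppose that an $r$-comb planted at time $s$ stays in its window on $[s,t]$. At time $t$ we have $x_0<\dots<x_n$ and $\zl<\zu$, and the following hold.
\begin{enumerate}
\item For odd $i<j$, the light fluid has area at least $\kappa(j-i)r/5$ in $(x_i,x_j)\times(\zl,\zu)$. It has area at most $2H(j-i)r$ in $(x_i,x_j)\times(\zl,\infty)$.
\item For even $i<j$, the heavy fluid has area at least $\kappa(j-i)r/5$ in $(x_i,x_j)\times(\zl,\zu)$. It has area at most $2H(j-i)r$ in $(x_i,x_j)\times(-\infty,\zu)$.
\item $x_5-x_1\le N^{-2/3}(x_n-x_0)$.
\item The set $\{x\in(x_1,x_5)\mid\eta(t,x)<z_2\}$ has measure at least $\frac\kappa{50H}(x_5-x_1)$.
\end{enumerate}
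\end{lemma}

\begin{proof}
Since $U_r\subset U_{Nr}$, (C3) and (i) show that the vertical order of the markers does not change on $[s,t]$. Thus $\zl<\zu$, and each of $\zl,\zu$ is the height of a fixed marker. Consecutive markers are of opposite types, and the light one is higher. By (C3) and (ii), their horizontal order does not change either.

For (1), consider either of the two moving regions and a light particle $q\notin E$. By (i), $q$ never touches a horizontal side of the region, corners included. By (ii), it never touches a vertical side, since each vertical side lies directly above a heavy marker. Hence the area of light fluid in the region differs from its value at time $s$ by at most $|E|\le\gamma r/8\le\kappa r/640$. At time $s$ we have $(\ell_-,\ell_+)\subset(\zl,\zu)$. At that time the interval $(x_i,x_j)$ contains $j-i-1\ge(j-i)/2$ of the intervals $I_k$, and its length is at most $(j-i+1)r$. By (T2), both initial areas lie between $\kappa(j-i)r/4$ and $H(j-i+1)r$. This proves (1), and (2) is symmetric.

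Let $h=\zu-\zl$. We bound the light part of $(x_1,x_5)\times(\zl,\zu)$ by (1) with $(i,j)=(1,5)$, and its heavy part by (2) with $(i,j)=(0,6)$. We also use the lower bound in (2) with $(i,j)=(0,n)$. The results are
\begin{equation}\label{areas}
h(x_5-x_1)\le20Hr,\qquad h(x_n-x_0)\ge\kappa nr/5 .
\end{equation}
With \eqref{constants} these give (3). Finally, by (2) with $(i,j)=(2,4)$, the set $\{x\in(x_1,x_5)\mid\eta<\zu\}$ has measure at least $2\kappa r/(5h)$. Since $\zu\le z_2$, (4) follows from \eqref{areas}.
\end{proof}

\subsection{The length of a comb}\label{length}

Lemma \ref{trap} still allows a comb to become long and flat. We first show that this cannot be the case at a time when $a$ is small, whatever happened before.

\begin{lemma}\label{calm}
In the setting of Lemma \ref{trap}, assume also that $a(t)\le Nr$. Then at time $t$,
\[
x_n-x_0\le Nr,\qquad\zl<\ell_+,\qquad\zu>\ell_- .
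\]
\end{lemma}

\begin{proof}
Let $I=(x_1,x_{n-1})$ and $I^*=(x_0,x_n)$. We suppress $t$. Since $n-4\ge n/2$, Lemma \ref{trap} gives
\begin{equation}\label{masses}
\frac{\kappa nr}{10}\le|I|F_I^+(\zl)\le2Hnr,\qquad\frac{\kappa nr}{10}\le|I|F_I^-(\zu)\le|I^*|F_{I^*}^-(\zu)\le2Hnr .
\end{equation}
In particular $|I|\ge\kappa nr/(10H)\ge r$. By \eqref{typical}, both $I$ and $I^*$ are typical.

Since $\zl<\zu$, either $\zl\le0$ or $\zu\ge0$. By \eqref{kappa} and monotonicity in $z$, one of the numbers $F_I^+(\zl)$ and $F_I^-(\zu)$ is at least $\kappa/2$. The upper bounds in \eqref{masses} then give $|I|\le4Hnr/\kappa$. The lower bounds now show that both numbers are at least $\kappa^2/(40H)=2\gamma$. Hence
\[
F^+(\zl)\ge\tfrac32\gamma,\qquad F^-(\zu)\ge\tfrac32\gamma,\qquad F^-_{I^*}(\zu)\ge\gamma .
\]
The first two inequalities imply $\zl<\ell_+$ and $\zu>\ell_-$. The third and \eqref{masses} give $|I^*|\le2Hnr/\gamma=Nr$.
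\end{proof}

We now control the length at all times. This is the central estimate of the paper.

\begin{Proposition}\label{key}
Let $[s,t]\subset J$, and assume that $a(s)=r$ and $a\ge r$ on $[s,t]$. If an $r$-comb planted at time $s$ stays in its window on $[s,t]$, then
\[
x_n(t)-x_0(t)\le W_r(t).
\]
\end{Proposition}

\begin{proof}
We prove the statement for all $r$ with $\max_Ja\le N^mr$, by induction on $m\ge1$. If $a(t)\le Nr$, then Lemma \ref{calm} gives $x_n-x_0\le Nr\le W_r(t)$. This settles the case $m=1$.

Suppose that $a(t)>r':=Nr$. Let $s'$ be the last time in $[s,t]$ at which $a=r'$, so that $a\ge r'$ on $[s',t]$. Since $W_r=N^{-2/3}W_{r'}$, we have at all times
\begin{equation}\label{room}
2W_r+W_{r'}<2W_{r'} .
\end{equation}

\emph{Step 1 -- A coarser comb.} By Lemma \ref{calm} at time $s'$, all the points $x_k(s')$ lie in the closure of an open interval $I_3'$ of length $r'$. Complete it to a row of adjacent open intervals $I_0',\dots,I_n'$ of length $r'$. The row meets $U_r(s')$ and has length $(n+1)r'\le Nr'=W_{r'}(s')$. By \eqref{room} it lies in $U_{r'}(s')$, so by \eqref{typical} each $I_k'$ is typical at time $s'$. Using Lemma \ref{plant}, plant an $r'$-comb over this row at time $s'$, with no marker in the exceptional set $E$ of the given comb. Denote its abscissae by $x_k'$.

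At time $s'$, all the old markers lie strictly between $x_2'$ and $x_4'$. Moreover, every light marker of either comb is higher than every heavy marker of the other. This follows from (C1) for the new comb and the inequalities $\zl<\ell_+$, $\zu>\ell_-$ for the old one.

\emph{Step 2 -- The old comb is trapped.} Let $t'\in[s',t]$ be maximal such that the new comb stays in its window $U_{r'}$ on $[s',t']$. On this interval the markers of both combs lie in $U_{Nr}$. The new markers are outside $E$, so by (i) no old marker changes its vertical order with a new one. By (ii), the old light markers therefore stay between the heavy markers at $x_1'$ and $x_5'$. Likewise, the old heavy markers stay between the light markers at $x_2'$ and $x_4'$. Thus
\begin{equation}\label{inside}
[x_0,x_n]\subset[x_1',x_5']\quad\text{on }[s',t'].
\end{equation}

\emph{Step 3 -- Conclusion.} The induction hypothesis applies to the new comb on $[s',t']$, and gives $x_n'-x_0'\le W_{r'}$ at time $t'$. By \eqref{inside}, the interval $[x_0',x_n']$ meets $U_r(t')$. By \eqref{room}, it lies in the interior of $U_{r'}(t')$. Continuity and maximality force $t'=t$. Finally, \eqref{inside} and Lemma \ref{trap}(3) give, at time $t$,
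\[
x_n-x_0\le x_5'-x_1'\le N^{-2/3}(x_n'-x_0')\le N^{-2/3}W_{r'}=W_r .\qedhere
\]
\end{proof}

Nothing in Sections \ref{combs} and \ref{length} depends on the direction of time. The same statements hold for a comb that is followed backward from the time at which it is planted.

\subsection{Proof of Theorem \ref{rigidity}}

We continue to assume \eqref{kappa}, and derive a contradiction.

\emph{Step 1 -- Choice of the time interval.} Let
\[
R(t)=\Big(\frac{4H}{\gamma|\T|}\Big)^{1/2}\|\alpha(t)\|_0,\qquad e(t_0)=\int_{t_0}^\infty\big(\|\alpha\|_0^2+\|\omega\|_0^2\big)\,dt .
\]
The function $R$ is continuous and square integrable, and $e(t_0)\to0$ as $t_0\to\infty$. Also $R(t)>0$ for all $t$. Otherwise every interval would be typical at time $t$, and Lebesgue differentiation would give both $\eta\ge\kappa/2$ and $\eta\le-\kappa/2$ almost everywhere.

Let $t_0$ be a large time, to be fixed below, and let $0<r<R(t_0)$. Let $t_1$ be the first time after $t_0$ at which $R=r$. Put $J=[t_0,t_1]$ and $A(t,x)=\max\{\alpha(t,x),r\}$. Since $r\le R$ on $J$, we have $\|A(t)\|_0\le C\|\alpha(t)\|_0$ there. Hence
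\begin{equation}\label{cost}
\int_J\int_\T A\,\omega\,dx\,dt\le Ce(t_0).
\end{equation}
Here and below, $C$ is independent of $t_0$ and $r$.

\emph{Step 2 -- Most particles are guides.} For a particle $p$ with label in one period, let $\xi_p(t)$ be the abscissa of $X(t,p)$, and let $a_p(t)=A(t,\xi_p(t))$. Let $E^p$ denote the set $E_r(p)$ defined with the pair $(\xi_p,a_p)$. Since the flow preserves measure, \eqref{cost} gives
\begin{equation}\label{avg1}
\int\!\!\int_Ja_p(t)\,\omega(t,\xi_p(t))\,dt\,dp\le Ce(t_0).
\end{equation}
Let $W=N(Nr)^{2/3}A^{1/3}$. Since $A\ge r$, we have $W^2\le N^4rA$. Apply the periodic form of Lemma \ref{crossing}(1) to the set where $|x'-x|<3W(t,x)$. Together with Lemma \ref{crossing}(2), \eqref{shear} and \eqref{cost}, it gives
\begin{equation}\label{avg2}
\int|E^p|\,dp\le2\int_J\int_\T(6W)^2\omega\,dx\,dt\le Cr\,e(t_0).
\end{equation}

By \eqref{avg1}, \eqref{avg2} and Chebyshev's inequality, we can fix $t_0$ so that the following holds for every $r\in(0,R(t_0))$. For all $p$ outside a set of measure at most $\gamma|\T|/4$, the pair $(\xi_p,a_p)$ is a guide on $J$ and $|E^p|\le\delta r$. The particles with $a_p(t_1)>r$ have measure at most $H\|\alpha(t_1)\|_0^2/r^2=\gamma|\T|/4$. The light particles above $\ell_+$ at time $t_1$ have measure $\gamma|\T|$. So there is a set $\mathcal G_r$ of such light particles, with $|\mathcal G_r|\ge\gamma|\T|/2$, for which
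\[
(\xi_p,a_p)\text{ is a guide on }J,\qquad|E^p|\le\delta r,\qquad a_p(t_1)=r .
\]

\emph{Step 3 -- Following a comb backward.} Fix $p\in\mathcal G_r$ and use its guide. Choose adjacent intervals $I_0,\dots,I_n$ of length $r$ with $\xi_p(t_1)\in I_2$. They lie in $U_r(t_1)$ and are typical by \eqref{typical}. Plant an $r$-comb over them at time $t_1$ with $p_2=p$, and follow it backward in time.

As long as the comb stays in its window, Proposition \ref{key} bounds its length by $W_r$. Since $x_2=\xi_p$, all markers then lie within $W_r$ of the center of the window, whose half-width is $2W_r$. By continuity, the comb stays in its window on all of $J$. At time $t_0$ we obtain
\begin{equation}\label{short}
x_5-x_1\le Nr^{2/3}\max\{r,\|\alpha(t_0)\|_{L^\infty}\}^{1/3}.
\end{equation}
The right side is independent of $p$ and tends to zero with $r$.

\emph{Step 4 -- Conclusion.} For $\varrho>0$, let $Y_\varrho$ be the set of $(x,z)\in\Omega$ with $z<\eta(t_0,x)$ for which there is an open interval $I\ni x$ satisfying
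\[
|I|<\varrho,\qquad|I\cap\{\eta(t_0,\cdot)<z\}|>\frac\kappa{100H}|I| .
\]
Given $\varrho$, take $r$ small. By \eqref{short} and Lemma \ref{trap}(4), $X(t_0,p)\in Y_\varrho$ for almost every $p\in\mathcal G_r$. Hence $|Y_\varrho|\ge\gamma|\T|/2$ for every $\varrho>0$.

The sets $Y_\varrho$ decrease as $\varrho\downarrow0$. Their intersection contains no point whose abscissa is a Lebesgue point of $\eta(t_0,\cdot)$, so it is null. This contradiction proves Theorem \ref{rigidity}. \qed

\section{Overturning}

\subsection{Proof of Theorem \ref{main1}}

Suppose that $\cO(t)=0$ for all large $t$. By Lemma \ref{global}, Theorem \ref{rigidity} applies after a shift of time. For a graph, $\cP=\frac\beta2\|\eta\|_0^2\le C\|\eta\|_{L^1}$. Thus $\liminf\cP=0$. By Lemma \ref{global}, $\cP(t)\to0$, and hence $\chi(t)\to\bar\chi$ in $L^1$. Letting $t\to\infty$ in \eqref{energy} gives $\int_0^\infty\cD\le\cK(0)-\cP(0)$. This is the second assertion.

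If in addition $\cK(0)\le\cP(0)$, then $u=0$. So $\chi$ is constant in time and $\chi_0=\bar\chi$. This proves the first assertion. \qed

\subsection{Proof of Theorem \ref{main2}}

We have $\cO\le2\|\tilde\chi\|_{L^1}\le C\cP^{1/2}$. The bound $\cO\le C\iota e^{\Lambda t}$ therefore follows from Proposition \ref{escape} for $t\le T^\iota$, and from $\cO\le|\Omega|$ for $t\ge T^\iota$.

Suppose that the second assertion fails. Then there are $\iota_k\to0$ and corresponding weak solutions $(\chi_k,u_k)$ with
\begin{equation}\label{contra}
\cO_k(t)\le1/k\quad\text{for }T_k\le t\le T_k+k,\qquad\text{where }T_k=T^{\iota_k}.
\end{equation}
We compress the long initial stage by the change of time
\[
s=\iota_ke^{\Lambda t}-\theta_0\quad\text{for }t\le T_k,\qquad\quad s=t-T_k\quad\text{for }t\ge T_k .
\]
Set $\hat\chi_k(s)=\chi_k(t)$ and $\hat u_k(s)=u_k(t)\,dt/ds$. On $[-\theta_0,\iota_k-\theta_0]$ set $\hat\chi_k=\chi_k(0)$ and $\hat u_k=0$. Then $\hat\chi_k$ is transported by $\hat u_k$ on $[-\theta_0,\infty)$. By Proposition \ref{escape} and a splitting into unit time intervals,
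\[
\int_{-\theta_0}^0\|\hat u_k\|_1^2\,ds=\int_0^{T_k}\frac{\|u_k\|_1^2}{\Lambda\iota_ke^{\Lambda t}}\,dt\le C\sum_{i\ge0}\theta_0e^{-\Lambda i}\le C .
\]
Together with \eqref{energy}, this bounds $\hat u_k$ in $L^2(-\theta_0,\infty;V)$.

Pass to a subsequence along which $\hat u_k\rightharpoonup u$ in that space. By the transport equation and the Arzel\`a--Ascoli theorem, we may also assume that $\hat\chi_k\to\chi$ in $(H^1)^*$, locally uniformly in time. These two convergences let us pass to the limit in \eqref{transport} for smooth $\varphi$. Thus $\chi$ is transported by $u$, and $\chi(-\theta_0)=\bar\chi$. By Lemma \ref{flow}, $\chi$ is continuous into $L^1$ and each $\chi(s)$ is an indicator function. Weak convergence of indicator functions to an indicator function is strong, so $\hat\chi_k(s)\to\chi(s)$ in $L^1$ for every $s$.

By \eqref{contra}, $\chi(s)$ is the indicator of a subgraph for every $s\ge0$. The bound \eqref{Gbound} is uniform in $k$, so it holds for $\chi$ on $(0,\infty)$ by Fatou's lemma. Theorem \ref{rigidity} now gives $\liminf_{s\to\infty}\cP(s)=0$ for the limit. But Proposition \ref{escape} gives $\cP(s)\ge c$ for all $s\ge0$, a contradiction. \qed

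\subsection{Proof of Theorem \ref{main3}}

Consider a solution as in the statement. Since $\eta_+$ has zero mean and bounded slope, it is bounded. So $\eta$ is bounded too. The energy identity $\mathcal E'=-\cD$ then shows that $\cK$ is bounded and that $\int_0^\infty\cD<\infty$.

Fix $d'>d+\sup\eta_++1$, and work in the larger channel $\Omega'=\T\times(-b,d')$. By Lemma \ref{extension}, $u$ extends to a field in $L^2(0,\infty;V(\Omega'))$. The extension transports $\chi=\one_{\{z<\eta\}}$ and $\chi_+=\one_{\{z<d+\eta_+\}}$. Hence it transports the density $\rho=\rho_+\chi_+-\rj\chi$, which vanishes in the atmosphere. For $v\in V(\Omega')$, the stress conditions give
\[
\frac d{dt}\int\rho u\cdot v=\int\big[(\rho u\otimes u-\mu\D u):\nabla v-g\rho v_2\big],
\]
where the integrals are over the fluid. The proof of Lemma \ref{global}, with the bounds of Lemma \ref{extension}, therefore gives
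\begin{equation}\label{Grho}
\|G_\phi[\rho(t)]\|_0\le C_\phi\int_t^{t+1}\sqrt\cD\,ds\quad\text{for }\phi\in C_c^\infty(-b,d').
\end{equation}

We claim that $\eta_+(t)\to0$ uniformly. Any sequence of times tending to infinity has a subsequence along which $\eta_+\to\eta_\infty$ uniformly and $\rho\rightharpoonup\rho_\infty$ in $L^2$. By \eqref{Grho}, $\rho_\infty$ is independent of $x$. It is at least $\rho_-$ below the graph of $d+\eta_\infty$, and it vanishes above that graph. So $\eta_\infty$ is constant, and hence zero. This proves the claim.

Let $\phi\in C_c^\infty((-b,d)\cup(d,d'))$. By the claim, $G_\phi[\chi_+(t)]=0$ for large $t$. Thus \eqref{Grho} shows that $\|G_\phi[\chi(t)]\|_0$ is square integrable in time. Such functions $\phi$ are dense in $L^1(-b,d')$, so Theorem \ref{rigidity} applies in $\Omega'$ and gives $\liminf\|\eta(t)\|_0=0$.

It follows that $\lim\mathcal E(t)\ge0$. Since $\mathcal E$ is nonincreasing and $\mathcal E(0)\le0$, we conclude that $\mathcal E\equiv0$ and $u\equiv0$. Then $\eta$ is constant in time, so $\eta=0$. Finally, $\mathcal E=0$ gives $\eta_+=0$. \qed

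\appendix

\section{Analytic tools}

\subsection{The Lagrangian flow}

We use the following form of the DiPerna--Lions theorem.

\begin{lemma}\label{flow}
Let $u\in L^1_{loc}([0,\infty);V)$. There is a measurable flow $X(t,\cdot)$ on $\R\times[-b,d]$ that commutes with translation by the period and has the following properties.
\begin{enumerate}
\item For $p$ outside a null set, $t\mapsto X(t,p)$ is an absolutely continuous integral curve of $u$ with $X(0,p)=p$.
\item Each map $X(t,\cdot)$ preserves Lebesgue measure.
\item For $\chi_0\in L^\infty(\Omega)$, equation \eqref{transport} has a unique bounded solution. It is continuous into $L^1(\Omega)$, and for each $t$ we have $\chi(t,X(t,p))=\chi_0(p)$ for almost every $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $u$ by zero across the walls to a divergence-free $H^1$ field on a torus, apply \cite{DL}, and lift the trajectories.
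\end{proof}

\subsection{Crossings of pairs of particles}

Write $X(t,p)=(x(t,p),z(t,p))$, and let $J$ be a compact time interval of positive length.

\begin{lemma}\label{crossing}
The following hold.
\begin{enumerate}
\item Let $\mathcal U\subset J\times\R^2$ be bounded and relatively open. Consider the pairs $(p,q)$ such that, for some $t$, we have $z(t,p)=z(t,q)$ and $(t,x(t,p),x(t,q))\in\mathcal U$. Their measure is at most
\[
2\int_{\mathcal U}\int_{-b}^d|u_2(t,x,z)-u_2(t,x',z)|\,dz\,dx\,dx'\,dt .
\]
Suppose instead that $\mathcal U$ is relatively open and invariant under simultaneous translation of $x,x'$ by the period, with $|x-x'|$ bounded on $\mathcal U$. Then the same bound holds with $p$ and $x$ restricted to one period.
\item Suppose that $\chi(t)$ is the indicator of a subgraph for every $t\in J$. For almost every pair of a light particle $p$ and a heavy particle $q$, there is no $t\in J$ with $x(t,p)=x(t,q)$ and $z(t,p)>z(t,q)$.
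\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $f(t)=z(t,p)-z(t,q)$. By Fubini's theorem and the preservation of measure, for almost every pair we have $f(t)\ne0$ for almost every $t$. The set $S$ of times with $(t,x(t,p),x(t,q))\in\mathcal U$ is relatively open in $J$. If $f$ vanishes at a point of $S$, then $|f|$ passes between zero and a positive value on an interval contained in $S$. Hence
\[
\liminf_{\varsigma\downarrow0}\frac1\varsigma\int_S\one_{\{|f|<\varsigma\}}|f'|\,dt\ge1 .
\]
Integrate over $(p,q)$, apply Fatou's lemma, and change variables by the flow at each time. The measure in question is then at most
\[
\liminf_{\varsigma\downarrow0}\frac1\varsigma\int_{\mathcal U}\iint_{|z-z'|<\varsigma}|u_2(t,x,z)-u_2(t,x',z')|\,dz\,dz'\,dx\,dx'\,dt .
\]
By the continuity of translations in $L^1$, this equals the stated bound. In the periodic case we argue in the same way on the space of pairs modulo simultaneous translation.

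For (2), use $f(t)=x(t,p)-x(t,q)$ and the open condition $z(t,p)>z(t,q)$, and integrate only over light $p$ and heavy $q$. Per period, the bound becomes
\[
2\int_J\int_\T\iint_{z>z'}\chi(t,x,z)\big(1-\chi(t,x,z')\big)|u_1(t,x,z)-u_1(t,x,z')|\,dz\,dz'\,dx\,dt .
\]
The integrand vanishes almost everywhere when $\chi(t)$ is the indicator of a subgraph.
\end{proof}

\subsection{Extension across a Lipschitz surface}

\begin{lemma}\label{extension}
Let $h:\T\to(-b,d'-1)$ be Lipschitz, and let $U=\{-b<z<h(x)\}$. Let $u\in H^1(U)$ be divergence free and vanish on $\{z=-b\}$. Then
\[
\|u\|_{H^1(U)}\le C\|\D u\|_{L^2(U)},\qquad\|u\|_{L^4(U)}^2\le C\|u\|_{L^2(U)}\|u\|_{H^1(U)} .
\]
Moreover, $u$ has an extension in $V(\T\times(-b,d'))$ with norm at most $C\|\D u\|_{L^2(U)}$. The constants depend on $h$ only through a bound for its Lipschitz constant.
\end{lemma}

\begin{proof}
Extend $u$ by zero to $\tilde U=\{-b-1<z<h\}$. This domain is uniformly bi-Lipschitz equivalent to a flat channel, which gives the $L^4$ bound. We use the following form of Korn's inequality \cite{KO}. If a bounded domain $O$ is star-shaped with respect to a ball $B$, then
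\[
\|\nabla u\|_{L^2(O)}\le C\big(\|\D u\|_{L^2(O)}+\|\nabla u\|_{L^2(B)}\big),
\]
where $C$ depends only on the ratio of the diameters. Cut $\tilde U$ into vertical columns of a small width determined by the Lipschitz constant. Each column is star-shaped with respect to a ball below $\{z=-b\}$, where $u=0$. Summing over the columns and using Poincar\'e's inequality in $z$ gives the $H^1$ bound.

The stream function $\psi=-\int_{-b}^zu_1\,dz$ is periodic, belongs to $H^2(\tilde U)$, and satisfies $u=(-\partial_z\psi,\partial_x\psi)$. Extend it across the graph of $h$ by Stein's theorem \cite[Chapter VI]{St}, whose $H^2$ bound depends only on the Lipschitz constant. Cut it off near $\{z=d'\}$ and take its rotated gradient.
\end{proof}

In the proof of Theorem \ref{main3} we take at each time the extension of least norm. For a smooth solution it depends continuously on time.

\end{document}
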